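\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\medskipamount

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Spectral rigidity of arithmetic surfaces]{Almost All Cusped Arithmetic Surfaces Are Spectrally Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an arithmetic version of Wolpert's theorem that a generic hyperbolic surface is determined by its spectrum. Let $\Gamma$ be a subgroup of index $n\ge7$ in the modular group whose monodromy group contains $A_n$. Under a combinatorial condition on the cusps, we show that the length spectrum determines $\Gamma\backslash\HH$ up to isometry. Both hypotheses hold whenever $\Gamma$ has a cusp of prime width $p$ with $n/2<p\le n-3$. They also hold, with probability tending to $1$, for the random cusped surfaces of Brooks and Makover. In particular, the proportion of non-compact arithmetic surfaces of a given area which are determined by their length spectrum tends to $1$ as the area grows.
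\end{abstract}

\maketitle

\section{Introduction}

Orders in quaternion algebras entered inverse spectral geometry when Vign\'eras \cite{vigneras} used them to produce the first isospectral, non-isometric hyperbolic surfaces. Closed geodesics on her surfaces correspond to embeddings of quadratic orders, and the obstruction to isospectrality is the selectivity studied by Chinburg and Friedman \cite{cf} and by Linowitz \cite{linowitz}. Sunada \cite{sunada} later found a second source of examples, which uses only finite covers. In moduli space all such examples are exceptional:

\begin{theorem}[Wolpert \cite{wolpert}]\label{thm:wolpert}
Outside a proper real analytic subvariety of Teichm\"uller space, a closed hyperbolic surface is determined up to isometry by its length spectrum.
\end{theorem}

Arithmetic surfaces form a countable set, so Theorem \ref{thm:wolpert} says nothing about them. Their lengths have exponentially large multiplicities, which makes coincidences of spectra especially hard to exclude. We ask whether isospectrality is exceptional among arithmetic surfaces as well.

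All surfaces and orbifolds in this paper are orientable, hyperbolic and of finite area. The \emph{length spectrum} is the multiset of lengths of primitive hyperbolic conjugacy classes. For surfaces with cusps it carries the same information as the eigenvalues and resonances of the Laplacian \cite{muller,bjp}. We call $X$ \emph{spectrally rigid} if every $2$-orbifold with the same length spectrum is isometric to $X$.

Reid \cite{reid} showed that isospectral arithmetic surfaces are commensurable. Within a commensurability class, the closest result known to us is the following recent theorem, which we state in simplified form.

\begin{theorem}[Katz--McReynolds \cite{km}]\label{thm:km}
Let $X$ be a closed principal congruence surface coming from a maximal order of a quaternion algebra $B$, with level prime to $2$ and to the discriminant of $B$. Every closed surface isospectral to $X$ is a principal congruence surface of the same level for some maximal order of $B$.
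\end{theorem}

Congruence surfaces, however, are a vanishing proportion of all arithmetic surfaces, whose number grows superexponentially with the area \cite{bgls}. The proof of Theorem \ref{thm:km} recognizes a group from congruences satisfied by its traces, and a typical arithmetic group satisfies essentially none. Indeed, infinitely many finite index subgroups of the modular group $\PSL_2(\Z)$ have the same set of traces as the modular group itself \cite{lakeland}. We treat such groups, in the non-compact case, by using the exact multiplicities.

Let $\Gamma$ have index $n$ in the modular group. Its \emph{monodromy group} is the subgroup of $S_n$ given by the action on cosets. A cusp of $\Gamma$ is a cycle $\mathcal O$ of $z\mapsto z+1$ on the cosets. Its \emph{width} is $\#\mathcal O$. Its \emph{loop number} is the number of elements of $\mathcal O$ which $z\mapsto-1/z$ sends into $\mathcal O$. The main result of Section \ref{sec:rigidity} is:

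\begin{theorem}\label{thm:main}
Let $\Gamma$ be a subgroup of index $n\ge 7$ in the modular group, and assume the following conditions:
\begin{enumerate}
\item The monodromy group of $\Gamma$ contains $A_n$.
\item Either $\Gamma$ has exactly two cusps, or some prime $\ell$ divides the width of exactly one cusp and does not divide the loop number of that cusp.
\end{enumerate}
Then $\Gamma\backslash\HH$ is spectrally rigid. Moreover, every finite index subgroup of the modular group with the same length spectrum is conjugate to $\Gamma$ in $\PGL_2(\Z)$.
\end{theorem}

Some hypothesis is needed, since the modular group contains non-isometric Sunada pairs \cite{bd}. The following special case can be checked from a single cusp.

\begin{corollary}\label{cor:prime}
If a subgroup $\Gamma$ of index $n$ in the modular group has a cusp of prime width $p$ with $n/2<p\le n-3$, then $\Gamma\backslash\HH$ is spectrally rigid.
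\end{corollary}

In Section \ref{sec:random} we show that the hypotheses of Theorem \ref{thm:main} almost always hold. Recall that the cusped Brooks--Makover surface \cite{bm} of area $2\pi N$ is obtained by pairing the sides of $2N$ ideal triangles at random and gluing without shear.

\begin{theorem}\label{thm:generic}
Let $N\to\infty$.
\begin{enumerate}
\item The cusped Brooks--Makover surface of area $2\pi N$ is spectrally rigid with probability tending to $1$.
\item Among the isometry classes of non-compact arithmetic surfaces of area $2\pi N$, the proportion which are spectrally rigid tends to $1$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:main} has three steps. Since the length of a geodesic determines its trace modulo every prime, the spectrum determines the scattering determinants of many congruence twists of $\Gamma$ (Section \ref{sec:scattering}). Averaging over the characters of large auxiliary primes then allows us to perturb the scattering matrices of two isospectral groups, keeping their determinants equal, until both have corank one (Sections \ref{sec:hecke} and \ref{sec:perturb}). This leaves two scalar character sums which agree up to sign. The signs disappear modulo $2$, and what remains is a pointwise relation between the two monodromy representations (Section \ref{sec:proof}).

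Cusps are essential to this argument. The analogue of Theorem \ref{thm:generic} for closed arithmetic surfaces is not proved here.

\section{Notation}\label{sec:notation}

Let $\Lambda=\SL_2(\Z)$, and write $a,b,c,d$ for the entries of $\gamma\in\Lambda$. Set
\[
u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\delta_k=\begin{pmatrix}k&0\\0&1\end{pmatrix},\quad
\iota=\delta_{-1},\quad U=\langle u\rangle .
\]
An \emph{arc} is a double coset $U\gamma U$ with $c>0$. It is determined by its \emph{modulus} $c$ and the class of $d$ in $(\Z/c\Z)^\times$. Sums over $\gamma$ are sums over arcs. The map $\gamma\mapsto-\gamma^{-1}$ permutes the arcs of each modulus and replaces $d$ by $-d^{-1}$.

Write $[\nu]=\nu^{-2s}$. Let $\mathcal R$ be the set of formal series $x=\sum_{\nu\in\Q_{>0}}x_\nu[\nu]$ with complex coefficients, such that finitely many indices $\nu$ occur below any bound and finitely many primes occur in the denominators of the indices. This is a field, and every series with lowest term $1$ has a square root in it. If $\psi$ is a Dirichlet character whose modulus is prime to the denominators, put $x^\psi=\sum x_\nu\psi(\nu)[\nu]$. The map $x\mapsto x^\psi$ is a ring homomorphism on the subring where it is defined.

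A \emph{representation} of $\Lambda$ is always unitary, has finite image and is trivial on $-1$. Given a representation $\chi$, let $P$ be the orthogonal projection onto the $u$-fixed vectors. On the image of $P$ define
\[
F_\chi(\gamma)=P\chi(\gamma)P,\qquad \Phi_\chi=\sum_\gamma F_\chi(\gamma)[c].
\]
Up to a scalar gamma factor, $\Phi_\chi$ is the scattering matrix of $\chi$. If $\chi$ is real we use a real orthonormal basis, so that $F_\chi(\gamma^{-1})=F_\chi(\gamma)^T$ and $\Phi_\chi$ is symmetric.

Let $\widehat\Lambda$ be the profinite completion of $\Lambda$, and let $C$ be the congruence kernel, that is, the kernel of $\widehat\Lambda\to\SL_2(\widehat\Z)$. The group $\PGL_2(\Q)$ acts on $C$ by conjugation. For a locally constant function $f$ on $\widehat\Lambda$ we put
\[
f^C(\gamma)=\int_Cf(\gamma z)\,dz=\int_Cf(z\gamma)\,dz,
\]
using Haar probability measure. The function $f^C$ factors through a congruence quotient.

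\section{The scattering determinants associated to a spectrum}\label{sec:scattering}

Let $Z(s,\chi)$ be the Selberg zeta function of a cofinite Fuchsian group $\Delta$ and a finite-dimensional unitary representation $\chi$. Let $h$ be the size of the scattering matrix. Let $\mathcal D(s)\not\equiv0$ be the Dirichlet series left when the gamma factors are removed from the scattering determinant, with $\mathcal D=1$ if $h=0$. For the modular group $\mathcal D=\det\Phi_\chi$.

The functional equation expresses $Z(1-s,\chi)/Z(s,\chi)$ as the scattering determinant times explicit identity, parabolic and elliptic factors (\cite[pp.~499--501]{hejhal}, \cite[Proposition 3.1]{jls}). We need only the following consequence of it and Stirling's formula. On a fixed vertical line, as $t=\operatorname{Im}s\to+\infty$,
\begin{equation}\label{eq:fe}
\frac d{ds}\log\frac{Z(1-s,\chi)}{Z(s,\chi)\mathcal D(s)}
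=\alpha_1\operatorname{area}(\Delta\backslash\HH)\dim(\chi)\,t+\alpha_2h\log t+\alpha+o(1).
\end{equation}
Here $\alpha_1,\alpha_2$ are nonzero absolute constants and $\alpha$ is independent of $t$.

\begin{lemma}\label{lem:fe}
If two pairs $(\Delta,\chi)$ have the same zeta function, then they have the same values of $\operatorname{area}(\Delta\backslash\HH)\dim\chi$ and of $h$. The ratio of their series $\mathcal D$ has the form $x\nu^{-2s}$ with $x$ constant.
\end{lemma}

\begin{proof}
On a vertical line far to the right, the logarithmic derivative of the ratio is an absolutely convergent Dirichlet series. It is therefore bounded and almost periodic in $t$. By \eqref{eq:fe}, boundedness forces the coefficients of $t$ and $\log t$ to agree. The logarithmic derivative then has a limit, and an almost periodic function with a limit is constant.
\end{proof}

From now until the end of Section \ref{sec:rigidity}, $\Gamma$ is a subgroup of index $n$ in the modular group with at least two cusps, and $\Gamma'$ is a cofinite Fuchsian group with the same length spectrum.

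\begin{proposition}\label{prop:modular}
The group $\Gamma'$ is conjugate in $\PGL_2(\R)$ to a subgroup of index $n$ in the modular group, with as many cusps as $\Gamma$.
\end{proposition}

\begin{proof}
The areas and the numbers of cusps agree by Lemma \ref{lem:fe}. Work in the preimage of $\Gamma'$ in $\SL_2(\R)$, whose hyperbolic elements have integer traces. Given any element $g$, choose a hyperbolic $g_1$ whose attracting fixed point is not sent by $g$ to its repelling fixed point. Then $|\tr(gg_1^i)|\to\infty$, so these traces are integers for large $i$. The recurrence $\tr(gg_1^{i-1})=\tr(g_1)\tr(gg_1^i)-\tr(gg_1^{i+1})$ gives $\tr g\in\Z$.

The $\Z$-span of the group is thus an order in a quaternion algebra over $\Q$. There are parabolic elements, so the algebra is $M_2(\Q)$. Every order of $M_2(\Q)$ is conjugate into $M_2(\Z)$, and the Skolem--Noether theorem finishes the proof.
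\end{proof}

We may therefore assume that $\Gamma'$ lies in the modular group. Write the two permutation representations as $\rho=1\oplus\sigma$ and $\rho'=1\oplus\sigma'$. The Artin formalism \cite{vz} gives $Z(s,\sigma)=Z(s,\sigma')$. Put
\[
F=F_\sigma,\qquad\Phi=\Phi_\sigma,\qquad\Phi^{-1}=\sum_\nu G_\nu[\nu].
\]
Every object constructed from $\sigma$ has a counterpart constructed from $\sigma'$, which we mark with a prime.

Let $c_0$ be the larger of the lowest indices of $\det\Phi$ and $\det\Phi'$. Fix a finite set $S_0$ of primes containing those up to $\max(5,c_0)$, those dividing the orders of $\sigma(u)$ and $\sigma'(u)$, and those dividing the levels of the congruence representations carried by the $C$-fixed vectors of $\sigma$ and $\sigma'$.

A \emph{twist} consists of a finite set $Q$ of primes $p\equiv3\pmod4$ outside $S_0$, together with a nontrivial even character $\psi_p$ modulo each $p\in Q$. Each $\psi_p$ has odd order. Define
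\[
\tau_p(\gamma)=\begin{pmatrix}\psi_p(c)&0\\0&\bar\psi_p(c)\end{pmatrix}\ \text{ if }p\nmid c,\qquad
\tau_p(\gamma)=\sqrt p\begin{pmatrix}0&\psi_p(d)\\\bar\psi_p(d)&0\end{pmatrix}\ \text{ if }p\mid c,
\]
and let $\tau=\bigotimes_{p\in Q}\tau_p$. The rows of $\tau$ are indexed by $j\in\{\pm1\}^Q$. Let $E_j$ be the corresponding diagonal matrix unit, and let $\psi^j=\prod\psi_p^{j_p}$. Finally put
\[
M=\sum_\gamma F(\gamma)\otimes\tau(\gamma)\,[c],\qquad D=\prod_j(\det\Phi)^{\psi^j}.
\]
The matrix $M$ is symmetric. Its terms of index prime to $Q$ sum to $M_0=\sum_j\Phi^{\psi^j}\otimes E_j$, which has determinant $D$. The indices of $M_0^{-1}$ are at least $1/c_0$, so those of $M_0^{-1}(M-M_0)$ exceed $1$. Hence $\det M/D$ has lowest term $1$. Moreover the indices of $M^{-1}$ are at least $1/c_0$, and their denominators involve only primes of $S_0$.

\begin{proposition}\label{prop:twist}
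For every twist, $\det M/D=\det M'/D'$.
\end{proposition}

\begin{proof}
Let $I_p$ be the principal series of $\SL_2(\mathbb F_p)$ attached to $\psi_p$, and let $\pi_p$ be a cuspidal representation of $\PSL_2(\mathbb F_p)$ of dimension $p-1$. The virtual character $I_p-\pi_p$ equals $2$ at every element of trace $\pm2$. Every other conjugacy class is determined by its trace. Thus the virtual character $\Theta=\bigotimes_{p\in Q}(I_p-\pi_p)$ is an even function of the trace. Tensoring with $\Theta$ multiplies the contribution of each length to $\log Z$ by a factor depending only on that length, so $Z(s,\sigma\otimes\Theta)=Z(s,\sigma'\otimes\Theta)$.

Expand $\Theta$, clear denominators and apply Lemma \ref{lem:fe}. A summand containing a factor $\pi_p$ has no $u$-fixed vector, because $\pi_p$ has none and $u$ has order prime to $p$ on the other factors. Hence the determinants of $\Phi_{\sigma\otimes\bigotimes I_p}$ and $\Phi_{\sigma'\otimes\bigotimes I_p}$ agree up to a factor $x[\nu]$.

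By the same coprimality, $F_{\sigma\otimes\bigotimes I_p}=F\otimes\bigotimes F_{I_p}$. The calculation of $F_{I_p}$ is classical (compare \cite{huxley}). Realize $I_p$ on the functions on $\mathbb F_p^2\setminus\{0\}$ with $f(\lambda v)=\psi_p(\lambda)f(v)$, where $(\gamma f)(v)=f(v\gamma)$. In the basis $\psi_p(v_1)$, $\psi_p(v_2)1_{v_1=0}$ of the $u$-fixed vectors, $F_{I_p}(\gamma)$ is
\[
\begin{pmatrix}0&\bar\psi_p(c)/p\\\psi_p(c)&0\end{pmatrix}\ \text{ if }p\nmid c,\qquad
\begin{pmatrix}\bar\psi_p(d)&0\\0&\psi_p(d)\end{pmatrix}\ \text{ if }p\mid c.
\]
Multiplying on the left by $\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ and conjugating by a fixed diagonal matrix gives $\tau_p(\gamma)$. So $\det M/\det M'$ is a monomial, as is $D/D'$. Both sides of the asserted identity have lowest term $1$, and therefore they are equal.
\end{proof}

\section{Hecke translates}\label{sec:hecke}

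\subsection{Independence of translates}

The idea of applying the congruence subgroup property of $\SL_2(\Z[1/p])$ to noncongruence subgroups of $\Lambda$ goes back to Serre (see \cite{thompson}), and is developed in \cite{berger,cdt}. We need it in the following form.

\begin{lemma}\label{lem:stab}
If $K$ is a proper open normal subgroup of $C$, then its stabilizer $\Stab(K)$ in $\PGL_2(\Q)$ is commensurable with $\PSL_2(\Z)$.
\end{lemma}

\begin{proof}
Let $\widehat G$ be the completion of $\SL_2(\Q)$ in which $\widehat\Lambda$ is open, so that $\widehat G/C=\SL_2(\mathbb A_f)$. The closure in $\widehat G$ of the upper unipotent subgroup is a copy of $\mathbb A_f$. Fix a prime $p$, and let $H_p$ be the closed normal subgroup generated by $\Q_p\subset\mathbb A_f$. It maps onto $\SL_2(\Q_p)$. It is topologically generated by divisible subgroups, so it has no nontrivial continuous homomorphism to a profinite group.

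The quotient of the closure of $\SL_2(\Z[1/p])$ by $H_p$ is profinite. Every finite index subgroup of $\SL_2(\Z[1/p])$ is a congruence subgroup \cite{serre}, so $C$ has trivial image in this quotient. Thus $C\subset H_p$.

Let $C_0$ be the closure of $[H_p,C]$. If the image of $g\in\widehat G$ in $\SL_2(\Q_p)$ is trivial, then $y\mapsto[g,y]$ is a continuous homomorphism $H_p\to C/C_0$, hence trivial. Such elements $g$ generate $\widehat G$ together with $H_p$, so $C/C_0$ is central in $\widehat G/C_0$. By Moore's theorem \cite{moore}, a topological central extension of $\SL_2(\mathbb A_f)$ by a finite group which splits over $\SL_2(\Q)$ is trivial. If $C_0\ne C$, this would give a nontrivial finite quotient of $\widehat G$, and hence of $\SL_2(\Q)$, which is impossible. So $C_0=C$.

If $H_p$ normalized $K$, it would act trivially on $C/K$, giving $K\supset C_0=C$. Therefore the image in $\SL_2(\mathbb A_f)$ of the normalizer of $K$, which is open, meets each $\SL_2(\Q_p)$ in a proper open subgroup. Such subgroups are compact \cite{prasad}, and ours equals $\SL_2(\Z_p)$ for almost all $p$. The group $\Stab(K)$ normalizes all of them, so it lies in a compact subgroup of $\PGL_2(\mathbb A_f)$. It also contains a finite index subgroup of $\PSL_2(\Z)$, and the lemma follows.
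\end{proof}

Let $f$ be an even, locally constant, $U$-bi-invariant function on $\widehat\Lambda$. Let $m\ge1$ and $k\in\Q^\times$, and let $m_0$ be the product of $m$ with the numerator and denominator of $k$. For an arc $\gamma_0$ with bottom row $(q,d_0)$, where $q$ is prime to $m_0$, define the \emph{Hecke translate}
\[
(T_{m,k}f)(\gamma_0)=\sum_{c=qm,\ d\equiv kd_0\ (\mathrm{mod}\ q)}f(\gamma).
\]
Set $T_{m,k}f=0$ on the other arcs.

As a M\"obius transformation, $\gamma$ is $z\mapsto a/c-c^{-2}(z+d/c)^{-1}$. Comparing this with the same formula for $\gamma_0$, we see that the arcs in the sum are represented, once each, by those products $\beta_1\gamma_0\beta_2$ which lie in $\PSL_2(\Z)$, where
\begin{equation}\label{eq:beta}
\beta_1(z)=\frac z{km}+r_1,\qquad\beta_2^{-1}(z)=\frac{kz}m+r_2,
\end{equation}
and $r_1,r_2$ run over representatives of $m_0^{-1}\Z/\Z$. For fixed $\beta_1,\beta_2$, integrality is a congruence condition on $\gamma_0$. The map $\gamma_0\mapsto\gamma=\beta_1\gamma_0\beta_2$ extends continuously to the completions, and for $z\in C$ it satisfies
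\begin{equation}\label{eq:conj}
\gamma_0z\mapsto\gamma(\beta_2^{-1}z\beta_2),\qquad z\gamma_0\mapsto(\beta_1z\beta_1^{-1})\gamma .
\end{equation}
In particular, $T_{m,k}f$ extends to an even, locally constant function on $\widehat\Lambda$.

\begin{lemma}\label{lem:orth}
Let $\chi$ be a representation without nonzero $C$-fixed vectors. There is a finite set $\mathcal F\subset\Q^\times$ such that, for every twist, every matrix $Y$, all $m,m'\ge1$ and all $k\notin\mathcal F$,
\[
\bigl(T_{m,1}(F_\chi\otimes\tau)\cdot Y\cdot T_{m',k}(F_\chi\otimes\tau)\bigr)^C=0 .
\]
\end{lemma}

\begin{proof}
Consider the term of the product indexed by $(\beta_1,\beta_2)$ and $(\beta_1',\beta_2')$. The function $\tau$ is constant on cosets of $C$. By \eqref{eq:conj} and Schur orthogonality, the average of the term vanishes unless each of $\beta_2^{-1}\beta_2'$ and $\beta_1'\beta_1^{-1}$ carries the kernel of an irreducible constituent of $\chi|_C$ to the kernel of another.

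By Lemma \ref{lem:stab}, the elements with this property lie in finitely many cosets of $\PSL_2(\Z)$. The affine maps among them therefore have finitely many slopes. By \eqref{eq:beta}, the two slopes in question have product $k^{-2}$.
\end{proof}

\subsection{Arcs of prime modulus}

The next result is proved by Linnik's dispersion method.

\begin{proposition}\label{prop:primes}
Let $f$ be a locally constant, $U$-bi-invariant function on $\widehat\Lambda$ with $f^C=0$. Then, with $q$ running over primes,
\[
\sum_{q\le X}\log q\sum_{c=q}f(\gamma)=o(X^2).
\]
\end{proposition}

\begin{proof}
Let $R=\lfloor\log^2X\rfloor$. Let $\theta(q)=\log q$ for primes $2R<q\le X$, and let $\theta=0$ otherwise. For such a prime, each fraction $d/q\in(0,1)$ lies between consecutive Farey fractions $x_1/y_1<x_2/y_2$ of order $R$. Then
\[
(q,d)=v\gamma_y,\qquad\gamma_y=\begin{pmatrix}y_1&x_1\\y_2&x_2\end{pmatrix}\in\Lambda,
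\]
where $v$ is a positive integer vector. The vector $y$ runs over the primitive vectors with $y_1,y_2\le R<y_1+y_2$. Conversely, each positive $v$ with $v\cdot y=q$ is primitive and gives an arc $\gamma^{(v)}\gamma_y$, where $\gamma^{(v)}\in\Lambda$ is a chosen matrix with bottom row $v$.

Fix $\eta>0$. The Farey intervals with $\min(y_1,y_2)<\eta R$ have total length $O(\eta)$. They contribute $O(\eta X^2)$, and we discard them. Then $v$ takes $O_\eta(X^2/R^2)$ values. Split these into finitely many classes on each of which $g(y)=f(\gamma^{(v)}\gamma_y)$ is independent of $v$. By the Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{eq:disp}
\sum_{y,y'}g(y)\overline{g(y')}\sum_v\theta(v\cdot y)\theta(v\cdot y')=o(X^2R^2),
\end{equation}
where $v$ now runs over all positive integer vectors.

The terms with $y=y'$ contribute $O_\eta(X^2\log^2X)$. If $y\ne y'$, then $\Delta=|\det(y,y')|$ lies in $[1,R^2]$. Since $y,y'$ are primitive, the map $v\mapsto(v\cdot y,v\cdot y')$ identifies $\Z^2$ with a lattice $\{(x,x'):x'\equiv\lambda x\pmod\Delta\}$, where $\lambda$ is a unit. By the Siegel--Walfisz theorem the inner sum in \eqref{eq:disp} is
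\[
\frac{X^2}{R^2}\,V(y/R,y'/R)\frac\Delta{\varphi(\Delta)}+O(X^2\log^{-10}X).
\]
Here $V(\xi,\xi')$ is the area of $\{v>0:v\cdot\xi\le1,\ v\cdot\xi'\le1\}$, a continuous function on the compact range under consideration.

Write $\Delta/\varphi(\Delta)=\sum_{e\mid\Delta}\mu(e)^2/\varphi(e)$. There are $O(R^4/e)$ pairs with $e\mid\Delta\neq0$, and $\sum1/(e\varphi(e))$ converges. It is therefore enough to show, for fixed $e$ and uniformly in $y'$, that
\[
\sum_yg(y)\,1_{e\mid\det(y,y')}\,V(y/R,y'/R)=o(R^2).
\]
Identify primitive vectors with $\Lambda/U$ by taking first columns. Then $g(y)1_{e\mid\det(y,y')}$ is one of finitely many locally constant functions on $\widehat\Lambda$, and it has mean zero because $f^C=0$. Each orbit of primitive vectors under a finite index normal subgroup of $\Lambda$ is equidistributed, with respect to Lebesgue measure, in dilates of bounded Jordan regions \cite{em,veech}. These orbits have equal densities, since $\Lambda$ permutes them transitively. This proves the last estimate. Now let $\eta\to0$.
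\end{proof}

For a reduced residue class $\kappa$, let $\Av_\kappa$ denote the limit as $X\to\infty$ of the average over the primes $q\le X$ in $\kappa$, weighted by $(q-1)\log q$.

\begin{corollary}\label{cor:av}
Let $f$ be locally constant and $U$-bi-invariant, and suppose that the level of $f^C$ divides the modulus of $\kappa$. Then
\[
\Av_\kappa\Bigl(\frac1{q-1}\sum_{c=q}f(\gamma)\Bigr)=f^C(\gamma_\kappa),
\]
where $\gamma_\kappa\in\Lambda$ is any matrix with lower left entry in $\kappa$.
\end{corollary}

\begin{proof}
Such matrices form one double coset of $U$ in the congruence quotient. Apply Proposition \ref{prop:primes} to $(f-f^C)1_{c\in\kappa}$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{Perturbing the determinant identity}\label{sec:perturb}

In this subsection we show that Proposition \ref{prop:twist} survives certain perturbations of $M$ and $M'$. The hypotheses of Theorem \ref{thm:main} are not yet needed, and the constructions apply equally to $\sigma$ and $\sigma'$.

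Decompose $\sigma$ into its $C$-fixed part and the orthogonal complement. Let $F^\flat$ be $F$ with the first block replaced by zero. For $k\in\Q_{>0}$ define
\begin{equation}\label{eq:sigma}
\Sigma_k=\sum_{m,m',\nu}\ \sum_\pm[mm'\nu]\,\bigl(T_{m,1}F^\flat\cdot G_\nu\cdot T_{m',\pm k/(mm'\nu^2)}F^\flat\bigr)^C(w).
\end{equation}
By Lemma \ref{lem:orth}, a nonzero term has $\pm k/(mm'\nu^2)\in\mathcal F$. Since $\nu\ge1/c_0$, the sum is finite, and for sufficiently small $k$ no triple satisfies this condition.

Fix a twist. For a large prime $q$ and an even character $\psi$ modulo $q$, put
\[
A_\psi=\sum_{q\nmid m}[m]\sum_{c=qm}\psi(d)\,F^\flat(\gamma)\otimes\tau(\gamma).
\]
Then $A_\psi^T=A_{\bar\psi}$. If $\psi$ is nontrivial, we may replace $F^\flat$ by $F$ here. Indeed, the difference $(F-F^\flat)\otimes\tau$ is a $U$-bi-invariant congruence function of level prime to $q$. On arcs of modulus $qm$ it depends only on $d$ modulo $m$, so its sum against $\psi(d)$ vanishes.

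Define the symmetric matrix
\[
B_q(k)=\frac2{(q-1)^2}\sum_{\psi\text{ even}}\psi(k)\,(A_\psi)^{\bar\psi}\,(M^{-1})^{\bar\psi^2}\,(A_\psi^T)^{\bar\psi}.
\]

\begin{lemma}\label{lem:limit}
For each $k\in\Q_{>0}$ there is an integer $n_k$, divisible by $4$, with the following property. If no prime of $Q$ divides $n_k$, and $\kappa$ is a reduced class modulo a multiple of $n_k\prod_{p\in Q}p$ with $\kappa\equiv-1\pmod{n_k}$, then coefficient by coefficient
\[
\Av_\kappa B_q(k)=\sum_j\psi^j(\kappa)^2\,\Sigma_k^{\psi^j}\otimes E_j .
\]
In particular $\Sigma_k$ is symmetric.
\end{lemma}

\begin{proof}
Write $M^{-1}=\sum Y_\nu[\nu]$. By orthogonality of characters, $B_q(k)$ is the sum, over both signs and over $m,m',\nu$ prime to $q$, of
\[
\frac{[mm'\nu]}{q-1}\sum_{c=q}\bigl(T_{m,1}(F^\flat\otimes\tau)\cdot Y_\nu\cdot T_{m',\pm k/(mm'\nu^2)}(F^\flat\otimes\tau)\bigr)(\gamma).
\]
Each coefficient involves finitely many triples, because $\nu\ge1/c_0$. By Lemma \ref{lem:orth} and Corollary \ref{cor:av}, a term averages to zero unless $\pm k/(mm'\nu^2)\in\mathcal F$.

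Let $n_k$ be divisible by $4$, by the primes occurring in $k$ and in $\mathcal F$, and by the levels of the finitely many nonzero congruence functions in \eqref{eq:sigma}. In a surviving term, $m,m',\nu$ are integral at the primes of $Q$ and $mm'\nu^2$ is a unit there. So all three are prime to $Q$. It follows that $Y_\nu=\sum_j\psi^j(\nu)G_\nu\otimes E_j$, and that the two factors $\tau$ are $\sum_j\psi^j(qm)E_j$ and $\sum_j\psi^j(qm')E_j$. The functions in \eqref{eq:sigma} take the same value at $w$ and $-w$, so Corollary \ref{cor:av} gives the formula. Symmetry follows by taking $Q$ empty.
\end{proof}

\begin{proposition}\label{prop:perturb}
Let $k_1,\dots,k_r\in\Q_{>0}$, with repetitions allowed. There is a finite set of primes $S$ such that, for every twist with $Q\cap S=\emptyset$ and all $j_1,\dots,j_r\in\{\pm1\}^Q$, the matrix
\[
L=M+\sum_{i=1}^r\epsilon_i\,\Sigma_{k_i}^{\psi^{j_i}}\otimes E_{j_i}
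\]
satisfies $\det L/D=\det L'/D'$ in $\mathcal R[\epsilon_1,\dots,\epsilon_r]/(\epsilon_1^2,\dots,\epsilon_r^2)$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being Proposition \ref{prop:twist}. Assume the statement for $k_1,\dots,k_r$, and let $k=k_{r+1}$. Choose $k_0$ with $\Sigma_{k_0}=\Sigma'_{k_0}=0$. Enlarge $S$ to contain the prime divisors of $n_k,n_{k_0}$ and of their primed counterparts.

Fix a twist outside $S$ and indices $j_1,\dots,j_r$, and form $L$. Adjoin to the twist a large prime $q\equiv3\pmod4$ with a nontrivial even character $\psi$. Apply the inductive hypothesis to the enlarged twist and the indices $(j_i,+1)$. Apart from terms with index divisible by $q^2$ in the off-diagonal blocks, the matrix in question is
\begin{equation}\label{eq:block}
\begin{pmatrix}L^\psi&\sqrt q\,[q]A_\psi\\\sqrt q\,[q]A_\psi^T&M^{\bar\psi}\end{pmatrix}.
\end{equation}
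The part of its determinant with index prime to $q$ is the unit $\det L^\psi\det M^{\bar\psi}$. The part with index exactly divisible by $q^2$ is this unit multiplied by
\[
-q[q^2]\tr\bigl((L^{-1})^\psi A_\psi(M^{-1})^{\bar\psi}A_\psi^T\bigr).
\]
The normalizing factor $D^\psi D^{\bar\psi}$ has only indices prime to $q$. Hence the trace is the same for $\sigma$ and $\sigma'$.

Twist this equality by $\bar\psi$, multiply by $\psi(k)-\psi(k_0)$, and sum over $\psi$. The trivial character $\psi_0$ may be included, because its multiplier is zero. We find that
\[
\tr\bigl((L^{-1})^{\psi_0}(B_q(k)-B_q(k_0))\bigr)
\]
is the same for $\sigma$ and $\sigma'$. Any given coefficient of this series involves a fixed finite set of indices from each factor, and on these $\psi_0$ equals $1$ once $q$ is large. By Lemma \ref{lem:limit},
\[
\sum_j\psi^j(\kappa)^2\tr\bigl(L^{-1}(\Sigma_k^{\psi^j}\otimes E_j)\bigr)
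\]
is therefore the same for $\sigma$ and $\sigma'$, for every unit $\kappa$ modulo $\prod_{p\in Q}p$.

The characters $(\psi^j)^2$ are distinct, since each $\psi_p$ has odd order greater than $1$. So the traces agree for each $j$ separately. The identity $\det(L+\epsilon Y)=\det L\,(1+\epsilon\tr(L^{-1}Y))$, valid when $\epsilon^2=0$, completes the induction.
\end{proof}

\subsection{A rigidity theorem}\label{sec:proof}

We now assume conditions (1) and (2) of Theorem \ref{thm:main}. Condition (2) implies that there are at least two cusps, because the loop number of a unique cusp equals its width. We first record what each condition provides.

\begin{lemma}\label{lem:monodromy}
Let $K=\ker(\rho|_C)$. Then $\rho(C)=A_n$, and $\Stab(K)$ is $\PSL_2(\Z)$ or $\PGL_2(\Z)$. The conjugation action of $\Lambda$ on $C/K$ recovers $\rho$ through $\operatorname{Aut}(A_n)=S_n$. If $\iota\in\Stab(K)$, there is an orthogonal involution $J$ with $F(\iota\gamma\iota)=JF(\gamma)J$, and $J$ commutes with $\Phi$.
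\end{lemma}

\begin{proof}
The nonabelian composition factors of congruence quotients of $\Lambda$ are groups $\PSL_2(\mathbb F_p)$, and none of these is $A_n$ for $n\ge7$. So $\rho(C)\supset A_n$. Equality holds because every one-dimensional character of $\Lambda$ is a congruence character. By Lemma \ref{lem:stab}, $\Stab(K)$ is a discrete group containing $\PSL_2(\Z)$, which leaves the two stated possibilities. The claim about the conjugation action is immediate.

In the second case this action extends $\rho$ to $\PGL_2(\Z)$. Since $\iota$ normalizes $U$, we may take for $J$ the restriction of $\sigma(\iota)$ to the $u$-fixed vectors. It commutes with $\Phi$ because $\gamma\mapsto-\iota\gamma\iota$ permutes the arcs of each modulus.
\end{proof}

\begin{lemma}\label{lem:span}
Each $G_\nu$ is a finite $\mathcal R$-linear combination of the matrices $\Sigma_k$.
\end{lemma}

\begin{proof}
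The restriction $\sigma|_C$ is real and absolutely irreducible, with kernel $K$. So $F^\flat=F$, and Schur orthogonality gives $(FYF)^C=Y^T/(n-1)$.

By the proof of Lemma \ref{lem:orth}, a pair of arcs $\gamma,\gamma'$ contributes to \eqref{eq:sigma} only if $\gamma'=g_1\gamma g_2$ with $g_1,g_2$ affine maps in $\Stab(K)$. Thus either $\gamma'=\gamma$ as arcs, or $\iota\in\Stab(K)$ and $\gamma'=-\iota\gamma\iota$. In both cases $m=m'$ and $k=m^2\nu^2$. The pair contributes $G_\nu/(n-1)$, since $G_\nu$ is symmetric and commutes with $J$. There are $\varphi(m)$ choices of $\gamma$, so for $\lambda\in\Q_{>0}$
\[
\Sigma_{\lambda^2}=\frac{[\Stab(K):\PSL_2(\Z)]}{n-1}\sum_{m\ge1}\varphi(m)\,[\lambda m]\,G_{\lambda/m}.
\]
This system is triangular, and $G_\nu=0$ for $\nu<1/c_0$.
\end{proof}

\begin{lemma}\label{lem:simple}
There is a matrix $\Sigma$ in the complex span of the $G_\nu$ such that the polynomial $\det(F(w)+T\Sigma)$ has a simple root.
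\end{lemma}

\begin{proof}
If there are two cusps, the matrices have size one and any nonzero $G_\nu$ will do. Otherwise let $W$ be the diagonal matrix of widths, and let $w_1$ be the width divisible by $\ell$. In the basis of indicator functions of the cusps, $F_\rho(\gamma)=W^{-1}N(\gamma)$ with $N(\gamma)$ integral. The entry $N(w)_{11}$ is the loop number, which is prime to $\ell$.

Give Dirichlet series with rational coefficients of bounded denominator the multiplicative norm $\max_\nu|x_\nu|_\ell$. By the Cauchy--Binet formula, the coefficients of the characteristic polynomial of $\Phi_\rho F_\rho(w)$ have norm at most $|w_1|_\ell^{-2}$. The trace has exactly this norm, because the product of the two $(1,1)$ entries dominates the other terms. The Newton polygon shows that there is exactly one root of norm greater than $1$, counted with multiplicity. The eigenvalue on the constants is $\sum\varphi(c)[c]$, which has norm $1$. Hence $\Phi F(w)$ has a simple eigenvalue.

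The same is then true of the numerical matrix $\Phi(s)F(w)$ for large real $s$ outside a discrete set. For such an $s$, take $\Sigma=\Phi(s)^{-1}=\sum G_\nu\nu^{-2s}$.
\end{proof}

We can now reduce the matrix identities to a scalar one.

\begin{proposition}\label{prop:scalar}
There are a nonzero complex vector $\xi$ and a finite linear combination $g$ of entries of Hecke translates of $F'$ with the following property. If $f=\xi^TF\xi$, then
\[
\sum_{c=q}\psi(d)f(\gamma)=\pm\sum_{c=q}\psi(d)g(\gamma)
\]
for every large prime $q\equiv3\pmod4$ and every nontrivial even character $\psi$ modulo $q$. The sign may depend on $\psi$.
\end{proposition}

\begin{proof}
Take $\Sigma$ from Lemma \ref{lem:simple}. By Lemma \ref{lem:span} it is a finite sum $\sum x_k\Sigma_k$ with $x_k\in\mathcal R$. Put $\Sigma'=\sum x_k\Sigma_k'$.

The substitution $T\mapsto\epsilon_1+\dots+\epsilon_r$ embeds $\mathcal R[T]/(T^{r+1})$ in $\mathcal R[\epsilon_1,\dots,\epsilon_r]/(\epsilon_i^2)$. Apply Proposition \ref{prop:perturb} with each of our finitely many $k$ repeated sufficiently often. For twists with $\#Q\le1$ outside a fixed finite set, it follows that
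\begin{equation}\label{eq:pencil}
D^{-1}\det\Bigl(M+\sum_{k,j}T_{k,j}\,\Sigma_k^{\psi^j}\otimes E_j\Bigr)
\end{equation}
is the same polynomial in the variables $T_{k,j}$ for $\sigma$ and $\sigma'$.

Taking $Q$ empty gives
\[
\det(\Phi+T\Sigma)/\det\Phi=\det(\Phi'+T\Sigma')/\det\Phi' .
\]
The constant term of $\Phi$ is $F(w)$. By Hensel's lemma, the simple root in Lemma \ref{lem:simple} lifts to a simple root $t\in\mathcal R$ of this common polynomial. Therefore the symmetric matrices
\[
H=\adj(\Phi+t\Sigma)/\det\Phi,\qquad H'=\adj(\Phi'+t\Sigma')/\det\Phi'
\]
both have rank one. Every nonzero element of $\mathcal R$ is a square times some $[\mu]$. We may thus write $H=[\mu]vv^T$ and $H'=[\mu']v'v'^T$, where $v,v'$ are vectors over $\mathcal R$ and $v$ has lowest term $\xi[1]$ with $\xi\ne0$.

Now take $Q=\{q\}$ with $q$ large, and substitute $T_{k,j}=(tx_k)^{\psi^j}$ in \eqref{eq:pencil}. The matrix has the shape \eqref{eq:block}, with diagonal blocks $(\Phi+t\Sigma)^\psi$ and $(\Phi+t\Sigma)^{\bar\psi}$, and with $A_\psi$ formed from the empty twist. Comparing the terms whose index is exactly divisible by $q^2$ gives
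\[
\tr(H^\psi A_\psi H^{\bar\psi}A_\psi^T)=\tr(H'^\psi A'_\psi H'^{\bar\psi}A_\psi'^T).
\]
Both sides are squares, and so
\[
(v^\psi)^TA_\psi v^{\bar\psi}=\pm[\mu'/\mu]\,(v'^\psi)^TA'_\psi v'^{\bar\psi}.
\]
The coefficient of $[1]$ in this identity is the assertion, with
\[
g=\sum_{\lambda_1\lambda_2m=\mu/\mu'}(v'_{\lambda_1})^T\,(T_{m,\lambda_2/\lambda_1}F')\,v'_{\lambda_2}.
\]
This sum is finite and independent of $q$ and $\psi$.
\end{proof}

\begin{proposition}\label{prop:kernel}
Some $\PGL_2(\Q)$-conjugate of $K'=\ker(\rho'|_C)$ is contained in $K$.
\end{proposition}

\begin{proof}
With $f$ and $g$ as above, put
\[
f_*=(1+T_{1,-1})f,\qquad f_1=(1-T_{1,2})f_*,\qquad g_1=(1-T_{1,2})(1+T_{1,-1})g .
\]
Note that $f_*(\gamma)=f(\gamma)+f(\iota\gamma\iota)$, and that $(T_{1,2}f_*)(wz)=f_*(w\delta_2z\delta_2^{-1})$ for $z\in C$.

We claim that the finite set $\mathcal V=f_*(wC)$ has at least two elements and contains every value of $f_*$. Since $u$ normally generates $\Lambda$, we have $\rho(\Lambda)=\rho(wC)\rho(U)$. Hence a right $U$-invariant function of $\rho(\gamma)$ takes all its values on $wC$. Also, a nonzero matrix coefficient of $\sigma$ is nonconstant on $wC$. If $\iota\notin\Stab(K)$, then $\rho(z)$ and $\rho(\iota z\iota)$ range independently over $A_n$, and the claim follows by applying these remarks to $f$. If $\iota\in\Stab(K)$, then $f_*=\tr\bigl(F\cdot(\xi\xi^T+J\xi\xi^TJ)\bigr)$. The matrix $\xi\xi^T+J\xi\xi^TJ$ is nonzero, because $J\xi=\pm i\xi$ is impossible for an involution. The claim follows in this case too.

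Extend the $2$-adic absolute value to $\mathbb C$, and let $\omega>0$ be its maximum on $\mathcal V-\mathcal V$. On arcs of large prime modulus $q\equiv3\pmod4$, both $f_1$ and $g_1$ are functions on the group $(\Z/q\Z)^\times/\{\pm1\}$, which has odd order. Their Fourier coefficients vanish at the trivial character and agree up to sign at the others. So $f_1-g_1$ is twice the projection of $f_1$ onto a set of characters. This projection has $2$-integral coefficients, and $|f_1|_2\le\omega$. Therefore
\begin{equation}\label{eq:twoadic}
|f_1-g_1|_2\le\omega/2
\end{equation}
on all these arcs.

The inequality extends to $wC$. Indeed, let $\Lambda_1$ be a finite index normal subgroup modulo which $f_1$ and $g_1$ are defined, and let $e$ be four times its index. Any point of $-wC$ has the same image in $\Lambda/\Lambda_1$ as some $\gamma\in\Lambda$ with $c\equiv-1\pmod e$ and $d\ne0$. Right multiplication by powers of $\left(\begin{smallmatrix}1&0\\e&1\end{smallmatrix}\right)\in\Lambda_1$ moves $c$ through the progression $c+ed\Z$. By Dirichlet's theorem this progression contains arbitrarily large primes, all congruent to $3$ modulo $4$. As $f_1$ and $g_1$ are even, \eqref{eq:twoadic} holds on $wC$.

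By \eqref{eq:conj}, $g_1$ is constant on $wK^*$, where $K^*$ is a finite intersection of conjugates of $K'$. Suppose that the proposition is false. Then every conjugate of $K'$ surjects onto $C/K_i$ for every conjugate $K_i$ of $K$. Since $A_n$ is perfect, taking iterated commutators shows that $K^*$ does too.

Let $K_1,\dots,K_r$ be the distinct groups among the $x^{-1}Kx$ with $x\in\{1,\iota,\delta_2,\iota\delta_2\}$. The group $C$ surjects onto the product $\prod C/K_i$ of nonabelian simple groups. The image of $K^*$ is normal and surjects onto each factor, so it is the whole product. By Lemma \ref{lem:monodromy}, the conjugates by $1,\iota$ differ from those by $\delta_2,\iota\delta_2$. Thus $f_1$ takes every value in $\mathcal V-\mathcal V$ on $wK^*$. In particular it takes the value $0$ and a value of absolute value $\omega$. Since $g_1$ is constant there, this contradicts \eqref{eq:twoadic} and the ultrametric inequality.
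\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:kernel}, $xK'x^{-1}\subset K$ for some $x\in\PGL_2(\Q)$. Since $\rho'(C)\subset A_n$, equality holds and $\rho'(C)=A_n$. Lemma \ref{lem:monodromy}, whose proof uses only condition (1), now applies to both groups. It shows that $x$ normalizes $\PSL_2(\Z)$, so $x\in\PGL_2(\Z)$.

After conjugating $\Gamma'$ by $x$ we have $K'=K$. Both $\rho$ and $\rho'$ are then recovered from the conjugation action of $\Lambda$ on $C/K$. Every automorphism of $A_n$ is induced by $S_n$, so $\rho$ and $\rho'$ are isomorphic permutation representations. Hence $\Gamma$ and $\Gamma'$ are conjugate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prime}]
The inequalities force $n\ge8$. All other widths are less than $p$, so a power of $\rho(u)$ is a $p$-cycle. A transitive group containing a $p$-cycle with $p>n/2$ is primitive, and it contains $A_n$ by Jordan's theorem because $p\le n-3$. The loop number of the cusp is at least $2p-n>0$. It is less than $p$, since otherwise the cusp would be invariant under both $u$ and $w$. So condition (2) holds with $\ell=p$.
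\end{proof}

\section{A generic rigidity theorem}\label{sec:random}

Let $n=6N$. Let $\alpha,\beta\in S_n$ be independent uniformly random permutations without fixed points, of orders $2$ and $3$ respectively. Letting $w$ act as $\alpha$ and $u$ as $\beta\alpha$ defines an action of the modular group. The associated cover of the modular orbifold is the Brooks--Makover surface. Conditioned on transitivity, a point stabilizer is uniformly distributed among the torsion-free subgroups of index $n$.

We use two known results. First, the action is transitive with probability $1-O(1/n)$, and the law of $\beta\alpha$ is within $O(1/n)$, in total variation, of the uniform law on a coset of $A_n$. This is due to Chmutov and Pittel \cite{cp}, extending work of Gamburd \cite{gamburd}. Second, the proportion of elements of $S_n$ which lie in a transitive subgroup other than $A_n$ and $S_n$ tends to zero, by a theorem of {\L}uczak and Pyber \cite{lp}. Together these show that condition (1) of Theorem \ref{thm:main} holds with probability tending to $1$.

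\begin{proposition}\label{prop:random}
Condition (2) of Theorem \ref{thm:main} holds with probability tending to $1$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the set of integers in $[n^{0.55},n^{0.6}]$ with a prime factor $\ell>n^{0.3}$. For a uniform permutation, the number of cycles with length in $\mathcal W$ has mean and variance $\sum_{m\in\mathcal W}1/m$. This tends to infinity by Mertens' theorem. The expected number of pairs of cycles whose lengths share a prime factor $\ell>n^{0.3}$ is at most $\sum_{\ell>n^{0.3}}(1+\log n)^2/\ell^2=o(1)$. So, with probability tending to $1$, some width in $\mathcal W$ has a prime factor $\ell>n^{0.3}$ dividing no other width.

It remains to show that, with probability tending to $1$, every cusp with width in $[n^{0.55},n^{0.6}]$ has loop number strictly between $0$ and $n^{0.3}$. Fix $\beta$ and a point $x_0$, and reveal $\alpha$ along the sequence $y_i=\alpha x_i$, $x_{i+1}=\beta y_i$. If $Y=\{y_i\}$, the loop number is $\#(Y\cap\beta Y)$. It therefore lies between $J_0$ and $3J_0$, where $J_0$ is the number of cycles of $\beta$ containing at least two points of $Y$.

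Suppose that $y_0,\dots,y_{i-1}$ lie in distinct cycles of $\beta$ and that the cusp has not closed up. Then $x_i$ is still unmatched, as are at least $i-1$ of the points $\beta^2y_0,\dots,\beta^2y_{i-1}$. If $y_i$ is one of these points, then $J_0>0$. Hence the probability that the width is at least $n^{0.55}$ and $J_0=0$ is at most $\exp(-n^{0.1}/3)$ for large $n$.

For the upper bound, regard the cycles of $\beta$ as the vertices of a cubic graph whose edges are given by $\alpha$. The edges $\{x_i,y_i\}$ form a connected subgraph with all degrees at least $2$. If its first Betti number is $J_1$, it has $2J_1-2$ vertices of degree $3$, so $J_0\le2J_1$. Now $J_1$ counts the newly revealed edges which end at a vertex already visited. Each of the first $n^{0.6}$ steps produces such an edge with conditional probability at most $4n^{-0.4}$. By the binomial tail bound, the probability that the width is at most $n^{0.6}$ and $6J_1\ge n^{0.3}$ is at most $\exp(-n^{0.3}/6)$ for large $n$.

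A union bound over $x_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Part (1) follows from Theorem \ref{thm:main}, Proposition \ref{prop:random} and the discussion preceding it.

For part (2), Stirling's formula shows that the modular group has $(6N/e)^Ne^{o(N)}$ torsion-free subgroups of index $n=6N$. By part (1), almost all of them satisfy the hypotheses of Theorem \ref{thm:main}. A subgroup which is not its own normalizer is normal of prime index $p$ in a subgroup of index $n/p$, which has $O(n/p)$ generators. The modular group has at most $m^{m/6}e^{O(m)}$ subgroups of index $m$, so there are at most $n^{n/12}e^{O(n)}$ subgroups of this kind. This is negligible, and therefore almost all conjugacy classes satisfy the hypotheses. By Theorem \ref{thm:main}, each of the resulting surfaces comes from at most two conjugacy classes. This proves (2) among the covers of the modular orbifold, and shows that they form $(6N/e)^Ne^{o(N)}$ isometry classes.

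Every other non-compact arithmetic surface covers the quotient of $\HH$ by the normalizer of $\Gamma_0(m)$, for some squarefree $m>1$ \cite{helling}. This group has Euler characteristic $-\mu$, where
\[
\mu=\frac16\prod_{p\mid m}\frac{p+1}2\ge\frac14 .
\]
It is a free product of $r\le2\mu+2$ cyclic groups of orders $2,3,4,6$ or $\infty$. A surface of area $2\pi N$ corresponds to a torsion-free subgroup of index $i=N/\mu$. Counting permutation actions and using Stirling's formula, we see that the number of these subgroups is at most
\[
i\,(c_1\sqrt i)^r(i/e)^N=i\,(c_1\sqrt i)^r(6\mu)^{-N}(6N/e)^N,
\]
where $c_1$ is an absolute constant. The factor $(c_1\sqrt i)^r$ is $e^{o(N)}$ if $\mu\le\sqrt N$, and is $e^{O(N)}$ in any case. Only polynomially many $m$ have $\mu\le N$. These surfaces therefore number at most $(2/3)^N(6N/e)^Ne^{o(N)}$, which is negligible.
\end{proof}

\begin{thebibliography}{99}

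\bibitem{bgls} M. Belolipetsky, T. Gelander, A. Lubotzky and A. Shalev, \emph{Counting arithmetic lattices and surfaces}, Ann. of Math. 172 (2010).

\bibitem{berger} G. Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad. Sci. Paris 319 (1994).

\bibitem{bjp} D. Borthwick, C. Judge and P. Perry, \emph{Selberg's zeta function and the spectral geometry of geometrically finite hyperbolic surfaces}, Comment. Math. Helv. 80 (2005).

\bibitem{bd} R. Brooks and O. Davidovich, \emph{Isoscattering on surfaces}, J. Geom. Anal. 13 (2003).

\bibitem{bm} R. Brooks and E. Makover, \emph{Random construction of Riemann surfaces}, J. Differential Geom. 68 (2004).

\bibitem{cdt} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem{cf} T. Chinburg and E. Friedman, \emph{An embedding theorem for quaternion algebras}, J. London Math. Soc. 60 (1999).

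\bibitem{cp} S. Chmutov and B. Pittel, \emph{On a surface formed by randomly gluing together polygonal discs}, Adv. in Appl. Math. 73 (2016).

\bibitem{em} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem{gamburd} A. Gamburd, \emph{Poisson--Dirichlet distribution for random Belyi surfaces}, Ann. Probab. 34 (2006).

\bibitem{hejhal} D. Hejhal, \emph{The Selberg trace formula for $\PSL(2,\R)$, Vol. 2}, Lecture Notes in Math. 1001, Springer, 1983.

\bibitem{helling} H. Helling, \emph{Bestimmung der Kommensurabilit\"atsklasse der Hilbertschen Modulgruppe}, Math. Z. 92 (1966).

\bibitem{huxley} M. N. Huxley, \emph{Scattering matrices for congruence subgroups}, in Modular forms (Durham, 1983), Horwood, 1984.

\bibitem{jls} J. Jorgenson, M. Lee and L. Smajlovi\'c, \emph{On the functional equation of twisted Ruelle zeta function and Fried's conjecture}, arXiv:2402.02959.

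\bibitem{km} J. Katz and D. B. McReynolds, \emph{Isospectral congruence manifolds, spectral rigidity, and a converse to Vign\'eras}, arXiv:2610.39874.

\bibitem{lakeland} G. Lakeland, \emph{Equivalent trace sets for arithmetic Fuchsian groups}, arXiv:1312.7771.

\bibitem{linowitz} B. Linowitz, \emph{Selectivity in quaternion algebras}, J. Number Theory 132 (2012).

\bibitem{lp} T. {\L}uczak and L. Pyber, \emph{On random generation of the symmetric group}, Combin. Probab. Comput. 2 (1993).

\bibitem{moore} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem{muller} W. M\"uller, \emph{Spectral geometry and scattering theory for certain complete surfaces of finite volume}, Invent. Math. 109 (1992).

\bibitem{prasad} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).

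\bibitem{reid} A. W. Reid, \emph{Isospectrality and commensurability of arithmetic hyperbolic 2- and 3-manifolds}, Duke Math. J. 65 (1992).

\bibitem{serre} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).

\bibitem{sunada} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985).

\bibitem{thompson} J. G. Thompson, \emph{Hecke operators and noncongruence subgroups} (with a letter from J.-P. Serre), in Group theory (Singapore, 1987), de Gruyter, 1989.

\bibitem{veech} W. A. Veech, \emph{Siegel measures}, Ann. of Math. 148 (1998).

\bibitem{vz} A. B. Venkov and P. G. Zograf, \emph{On analogues of the Artin factorization formulas in the spectral theory of automorphic functions connected with induced representations of Fuchsian groups}, Math. USSR Izv. 21 (1983).

\bibitem{vigneras} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980).

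\bibitem{wolpert} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
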